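# The largest families of plane curves with non-abelian fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all large $d$, we compute the dimension of the locus of irreducible plane curves of degree $d$ whose complement has non-abelian fundamental group, and we find the group of a general curve in each of its largest components. The singularities are arbitrary. The dimension is $\frac{13}{72}d^2+O(d)$, and the commutator subgroup depends only on $d\bmod 6$. More generally, all curves in a family of nearly maximal dimension are of quasi-torus type, and their groups are explicit quotients of the braid group $\mathbb B_3$.

## 1. Introduction

### 1.1. Principal results

By the *group* of a curve $B=\{F=0\}\subset\mathbb P^2$ we mean $\pi_1(\mathbb P^2\smallsetminus B)$. The classical irreducible curves with non-abelian group are those of *torus type*, $F=p^3+q^2$, introduced by O. Zariski [22]. In degree six, a long series of computations shows that these curves dominate: most sextics of torus type have group $\mathbb Z_2*\mathbb Z_3$, and most other irreducible sextics have abelian group. See A. Degtyarev [5], [6] and A. Akyol, A. Degtyarev [1].

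That work relies on $K3$-surfaces and on the enumeration of sets of singularities, neither of which is available in higher degree. We prove a precise version of the same principle in all large degrees.

A *quasi-torus structure* on a curve $B=\{F=0\}$ of degree $d$ is an identity of forms
$$rF=p^3+q^2,\qquad \deg p=2m,\quad \deg q=3m,\quad \deg r=t=6m-d,$$
where $p,q$ are coprime and $r$ is a constant or a proper power. Let $k$ be the greatest common divisor of the multiplicities of the prime factors of $r$. Thus, either $t=k=0$ or $k\ge2$. Put
$$G_{m,t,k}=\bigl\langle\sigma_1,\sigma_2\bigm|\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2,\ [\sigma_1^k,\sigma_2]=1,\ (\sigma_1\sigma_2)^{3m}=\sigma_1^t\bigr\rangle .$$
The abelianization of this group is $\mathbb Z_d$. Its commutator subgroup is the free group $F_2$ if $k=0$, and the fundamental group of the Brieskorn manifold $\Sigma(2,3,k)$ if $k\ge2$; see Remark 3.2.

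Let $N(j)=\frac12(j+1)(j+2)$ be the dimension of the space $S_j$ of ternary forms of degree $j$. Denote by $\mathcal N_d\subset\mathbb P(S_d)$ the constructible set of reduced irreducible curves with non-abelian group.

**Theorem 1.1.** *Let $d$ be sufficiently large. Define $t$, $k$, $\delta$ by Table 1 and put $m=(d+t)/6$. Then*
$$\dim\mathcal N_d=N(2m)+N(3m-t)-\lceil t/2\rceil m+\delta=\tfrac{13}{72}d^2+O(d).$$
*A general curve in any component of this dimension has a quasi-torus structure with these values of $t$ and $k$, and its group is $G_{m,t,k}$. If $d$ is even, there is only one such component.*

**Table 1.** The most frequent non-abelian groups $G$

| $d\bmod6$ | 0 | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|---|
| $t$ | 0 | 5 | 4 | 3 | 2 | 7 |
| $k$ | 0 | 5 | 2 | 3 | 2 | 7 |
| $\delta$ | $-1$ | 1 | 4 | 1 | 1 | 1 |
| $[G,G]$ | $F_2$ | $SL(2,\mathbb F_5)$ | $\mathbb Z_3$ | $Q_8$ | $\mathbb Z_3$ | $\pi_1\Sigma(2,3,7)$ |
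| order of $G$ | $\infty$ | $120d$ | $3d$ | $8d$ | $3d$ | $\infty$ |

Theorem 1.1 is proved in Section 5.3. It rests on the following converse to Zariski's construction, proved in Section 4.2.

**Theorem 1.2.** *For each $\eta>0$ there are $\epsilon>0$ and $d_0$ with the following property. Let $B\in\mathcal N_d$, $d\ge d_0$, and assume that the equisingular stratum of $B$ has dimension at least $(\frac{13}{72}-\epsilon)d^2$ at $B$. Then $B$ has a quasi-torus structure with $t\le\eta d$, and its group is the corresponding group $G_{m,t,k}$.*

For degrees divisible by six, no asymptotic assumption is needed.

**Theorem 1.3.** *For all $m\ge1$ one has $\dim\mathcal N_{6m}=N(2m)+N(3m)-1$. If $m\ge3$, there is only one component of this dimension, and its general member is a general curve of torus type.*

This theorem is also proved in Section 5.3.

### 1.2. Earlier work

Irreducible nodal curves have abelian groups, by W. Fulton [9] and P. Deligne [7]. M. V. Nori [17] proved that a curve with non-abelian group must have many singularities, and this is our starting point. His theorem does not by itself bound the dimension, since the singularities may impose dependent conditions. In fact, they do so for the largest families: for curves of torus type, the expected dimension is only $\frac16d^2+O(d)$.

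To control this superabundance we use the Castelnuovo function and a theorem of E. D. Davis [4]. These tools were brought to equisingular families by D. Barkats and developed by G.-M. Greuel, C. Lossen, and E. Shustin [11], who used them to prove smoothness and irreducibility. Curves of the form $ap^3+bq^2=0$, which appear below as an intermediate step, serve in [11] as examples of superabundant families with abelian groups.

The groups of general curves of torus type are due to M. Oka [18] and A. Némethi [16]; see [2] for a recent extension. I. Shimada [20] constructed curves with quasi-torus structures and finite non-abelian groups, and the families in Section 5.1 enlarge his. The idea of computing a group by making a coefficient of the equation an extra variable is found in [16] and [19].

In the opposite direction, a torus or quasi-torus structure is known to exist when the Alexander polynomial is nontrivial, for irreducible sextics (Oka's conjecture, see [5]) and for irreducible curves with nodes and cusps [3]. Theorem 1.2 assumes only that the group is non-abelian. For instance, it applies when $d$ is prime, in which case the Alexander polynomial is always trivial.

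In form, our results resemble the description of the largest component of the Noether–Lefschetz locus by M. Green [10] and C. Voisin [21].

### 1.3. Contents of the paper

In §2, we turn Nori's theorem into bounds on the Hilbert function of the equisingularity scheme. In §3, we compute the group of a curve satisfying $rF=ap^3+bq^2$, provided that most of its singularities are the obvious cusps. In §4, we show that a curve in a large family has such an equation. The parameters are counted in §5.

## 2. The equisingularity scheme

Throughout this section, $B=\{F=0\}$ is a curve in $\mathcal N_d$. We use the same letter for a form and for the divisor it defines.

### 2.1. Preliminaries

The reduced curves of degree $d$ fall into finitely many connected, locally closed equisingular strata, and the group is constant on each of them. A family of plane curve singularities with constant Milnor number $\mu$ is equisingular. For these facts, see [8] and [12].

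Let $I^{es}_P$ be the equisingularity ideal of a singular point $P$ of $B$, and let $\tau_P$ be its colength. This ideal contains $F$ and its partial derivatives. One has $\tau_P=1$ for a node, $\tau_P=2$ for a cusp $\mathbf A_2$, and $\tau_P\ge3$ otherwise.

Let $Z$ be the zero-dimensional scheme defined by these ideals, and let $I=\bigoplus I_j$ be its homogeneous ideal. By [11, Proposition 1.1], the stratum of $B$ has dimension at most
$$\dim I_d-1\tag{2.1}$$
at $B$.

Consider the *essential points* over $P$: the point $P$ itself and the infinitely near points of $B$ at which the reduced total transform is not a node. Let $m_Q$ be the multiplicity of the strict transform at an essential point $Q$. Let $\phi$ be the number of *free* essential points, that is, those lying on at most one exceptional curve. Then (see [13], [14])
$$\tau_P=\sum_Q\tfrac12m_Q(m_Q+1)-\phi-1.\tag{2.2}$$
Put $\nu_P=2$ if $P$ is a node and $\nu_P=\sum_Qm_Q^2$ otherwise. Note that $\mu_P\le\sum m_Q(m_Q-1)\le\nu_P$.

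We use the following case of Nori's theorem [17, Proposition 3.27]. Let $C$ be an irreducible nodal curve with $n$ nodes on a smooth projective surface $X$, meeting a curve $E$ transversally. If $C^2>2n$, then the kernel of $\pi_1(X\smallsetminus(C\cup E))\to\pi_1(X\smallsetminus E)$ is abelian.

Blow up the essential points over all singularities of $B$ other than nodes, and take for $E$ the exceptional divisor. Then $X\smallsetminus E$ is simply connected. Since the group of $B$ is non-abelian, we get
$$\sum_P\nu_P\ge d^2.\tag{2.3}$$

### 2.2. Residual schemes

**Lemma 2.1.** *One has $\nu_P\le2\tau_P+2$. Furthermore, $3\tau_P-\nu_P=0$ for a cusp, and $3\tau_P-\nu_P\ge\frac13\tau_P$ for any other singular point.*

*Proof.* At a free essential point of multiplicity one, the strict transform is smooth and tangent to the exceptional curve. Hence, the next point is essential and not free. Distinct points have distinct successors, so $\sum m_Q\ge2\phi$, and (2.2) gives the first inequality.

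For a node $(\tau,\nu)=(1,2)$, and for a cusp $(\tau,\nu)=(2,6)$. If $\tau\ge3$, then $3\tau-\nu\ge\tau-2\ge\frac13\tau$. ∎

For a nonzero form $D$, let $Z:D$ be the residual scheme, defined by the ideal quotient. Its degree is $\deg Z-\deg(Z\cap D)$.

**Lemma 2.2.** *If $\deg D=e<d$, then $\deg(Z:D)\ge\frac13d(d-2e)$. In particular, $\deg Z\ge\frac13d^2$.*

*Proof.* At a singular point $P$, let $\lambda_P$ be the length of $Z\cap D$ and let $i_P=(D\cdot B)_P$. The latter is finite because $B$ is irreducible. We claim that
$$3(\tau_P-\lambda_P)\ge\nu_P-2i_P.$$
If $D(P)\neq0$, this follows from Lemma 2.1.

Suppose that $D(P)=0$. The partial derivatives of $F$ cannot all lie in the local ideal $(F,D)$. Otherwise, the restriction of $F$ to a parametrized branch of $D$, a nonzero series vanishing at the origin, would divide its own derivative. Hence $(F,D)\subsetneq I^{es}_P+(D)$ and $\lambda_P\le i_P-1$. Therefore,
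$$3(\tau_P-\lambda_P)\ge2(\tau_P-\lambda_P)\ge(\nu_P-2)-2(i_P-1),$$
as claimed. Sum over $P$ and apply (2.3) and Bézout's theorem. ∎

### 2.3. The Castelnuovo function

Put $H(j)=N(j)-\dim I_j$ and $h(j)=H(j)-H(j-1)$. Let $j_0$ be the least degree in which $I$ is nonzero. We need the following facts; see [4] and [11, §1].

1. One has $h(j)=j+1$ for $0\le j<j_0$. For $j\ge j_0-1$, the function $h$ is non-negative and non-increasing. Its total sum is $\deg Z$.
2. (Davis' theorem.) Suppose that $h(j)=h(j+1)=e>0$ for some $j\ge j_0$. Then the forms in $I_j$ have a common factor $D$ of degree $e$, and $\deg(Z\cap D)=\sum_i\min\{h(i),e\}$.

The partial derivatives of $F$ lie in $I_{d-1}$ and have no common factor. Thus $j_0<d$, and from $j=d-1$ on, $h$ decreases strictly until it vanishes. Writing $s=h(d+1)$, we obtain
$$H(d)\ge\deg Z-\tfrac12s(s+1).\tag{2.4}$$

**Lemma 2.3.** *There is an integer $e$, $0<e<d$, such that*
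$$H(d)\ge\sum_{j=0}^d\min\{h(j),e\}+\max\bigl\{0,\tfrac13d(d-2e)\bigr\}\tag{2.5}$$
*and, if $s>0$,*
$$h(j)\ge\min\{j+1,\ e,\ s+d+1-j\}\qquad\text{for }0\le j\le d.\tag{2.6}$$

*Proof.* Let $e$ be the least value to which Davis' theorem applies, and let $D$ be the corresponding form. If there is no such value, let $e=j_0$ and take $0\ne D\in I_{j_0}$. In both cases $e\le j_0$, one has $h(j)\le e$ for $j>d$, and
$$\deg(Z:D)=\sum_j\max\{0,h(j)-e\}.$$
Now (2.5) follows from Lemma 2.2.

Let $s>0$ and $j_0\le j\le d$. By the choice of $e$, either $h(j)\ge e$ or $h(j)\ge h(j+1)+1$. Descending induction gives (2.6) in this range. For $j<j_0$ it is immediate. ∎

## 3. The fundamental groups

In this section we consider an identity of nonzero forms
$$rF=ap^3+bq^2,\tag{3.1}$$
where the two summands are coprime, $a$ is cube-free, and $b$ is square-free. The three terms are then pairwise coprime. Let $d=\deg F$ and $t=\deg r$, and assume that $n=\deg q-t\ge1$. Define $k$ from $r$ as in Section 1.1; for now we allow $k=1$.

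### 3.1. An auxiliary surface

Fix a nonzero form $w\in S_{n-1}$ coprime to $F$. Introduce a fourth coordinate $v$, and let $X\subset\mathbb P^3$ be the surface
$$F+2bqw\,v+brw^2v^2=0.$$
Its section by a plane $v=L$, $L\in S_1$, is the curve $F_L=0$, where
$$rF_L=ap^3+b(q+rwL)^2.\tag{3.2}$$

**Lemma 3.1.** *Assume that $p$ has a simple prime factor not dividing $a$. If $a$ and $b$ are constants and $k\ne1$, then $\pi_1(\mathbb P^3\smallsetminus X)\cong G_{m,t,k}$, where $6m=d+t$. Otherwise, this group is cyclic.*

*Proof.* Put $\Phi=F+2bqv+brv^2$, so that $r\Phi=ap^3+b(q+rv)^2$. Let
$$W=\{(x,v)\in\mathbb C^3\times\mathbb C:\Phi\ne0\}.$$
The map $(x,v)\mapsto(x,wv)$ from the complement of the cone over $X$ to $W$ is an isomorphism over $\{w\ne0\}$. In both spaces, each prime factor of $w$ defines a nonempty irreducible divisor. Its meridian can be drawn in the slice $v=0$, on which the map is the identity. Hence the map induces an isomorphism of fundamental groups. It follows that $\pi_1(\mathbb P^3\smallsetminus X)$ is the quotient of $\pi_1(W)$ by the class of an orbit $(\lambda x,\lambda^nv)$, $|\lambda|=1$.

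*Generators.* Over $T=\{abpr\ne0\}\subset\mathbb C^3$, the roots
$$v_\pm=\frac{-q\pm\sqrt{-ap^3/b}}{r}$$
of $\Phi$ are finite and distinct. Thus, over $T$, the space $W$ is a locally trivial bundle whose fiber is a twice punctured line.

The coefficients of $\Phi$ have no common factor, so $W$ has a local section near a general point of any divisor in $\mathbb C^3$. Hence the meridians that normally generate $\pi_1(T)$ lift to loops contractible in $W$. Consequently, $\pi_1(W)$ is generated by a geometric basis $\alpha,\beta$ of one fiber.

Up to simultaneous conjugation, any two geometric bases, possibly transported from other fibers, differ by a power of
$$\sigma\colon(\alpha,\beta)\mapsto(\alpha\beta\alpha^{-1},\alpha).$$

*Relations.* Take a small disk, with coordinate $\xi$, transversal to a component of $\{abpr=0\}$ at a general point. Use a constant local section as the base point. The monodromy along the boundary of the disk then acts trivially on the image of the fiber group in $\pi_1(W)$. There are three cases.

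1. *The component has multiplicity $j>0$ in $ap^3$.* The roots stay finite, and $v_+-v_-$ is of order $\xi^{j/2}$. The monodromy is $\sigma^j$.

   By assumption, $j=3$ occurs, which gives $\alpha\beta\alpha=\beta\alpha\beta$. Conjugation by $\alpha\beta\alpha$ then interchanges $\alpha$ and $\beta$. It follows that all geometric bases, in either order, are simultaneously conjugate in $\pi_1(W)$. Hence all further relations can be written in the same basis.

   If the component divides $a$, then $3\nmid j$. The relations $\sigma^j=\sigma^3=\mathrm{id}$ then give $\alpha=\beta$.

2. *The component divides $b$.* The roots behave as $\pm\mathrm{const}\cdot\xi^{-1/2}$. The monodromy interchanges the two lassos running from $v=0$ to the roots along straight segments. Again $\alpha=\beta$.

3. *The component has multiplicity $j>0$ in $r$.* One root stays finite, and the other behaves as $\mathrm{const}\cdot\xi^{-j}$. The second root travels $j$ times around both the first one and the base point. This gives $[\alpha^j,\beta]=1$.

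Thus $\pi_1(W)$ is cyclic unless $a,b$ are constants and $k\ne1$. In the remaining case, we can assume $a=b=1$, and we have an epimorphism
$$T_k:=\mathbb B_3/[\sigma_1^k,\sigma_2]\twoheadrightarrow\pi_1(W),\qquad\sigma_1\mapsto\alpha,\quad\sigma_2\mapsto\beta.$$

*Injectivity.* The map $\psi=(p,q+rv)$ sends $W\cap\{r\ne0\}$ to the complement of the curve $y_1^3+y_2^2=0$ in $\mathbb C^2$, whose fundamental group is $\mathbb B_3$. It takes $\alpha,\beta$ to a pair of Artin generators.

For a loop $\gamma$, let $\omega(\gamma)$ be the winding number of $r$ along $\gamma$; it is a multiple of $k$. Since $\sigma_1^k$ is central in $T_k$, the formula
$$\theta(\gamma)=\psi_*(\gamma)\,\sigma_1^{-\omega(\gamma)}$$
defines a homomorphism to $T_k$.

Consider a component of $\{r=0\}$ of multiplicity $j$. A general point of it is mapped by $\psi$ to a smooth point of the cuspidal curve, with contact of order $j$. Hence $\psi_*$ takes its meridian to a conjugate of $\sigma_1^j$, and $\theta$ kills this meridian. Thus $\theta$ descends to $\pi_1(W)$ and is inverse to the epimorphism above.

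Finally, $\psi$ takes the orbit to the loop $(\lambda^{2m}y_1,\lambda^{3m}y_2)$, whose class is $(\sigma_1\sigma_2)^{3m}$. The winding number of $r$ along the orbit is $t$. This gives the last relation of $G_{m,t,k}$. ∎

**Remark 3.2.** Factoring $T_k$ by a central element with nonzero image in the abelianization $\mathbb Z$ does not change the commutator subgroup. Hence $G_{m,t,k}$, $T_k$, and $\mathbb B_3/\sigma_1^k$ have the same commutator subgroup. For $k=0$ it is $F_2$. For $k\ge2$ it is the fundamental group of the $k$-fold cyclic covering of $S^3$ branched along the trefoil, which is $\Sigma(2,3,k)$.

This group is $\mathbb Z_3$, $Q_8$, $SL(2,\mathbb F_3)$, $SL(2,\mathbb F_5)$ for $k=2,3,4,5$, respectively, and it is infinite for $k\ge6$; see [15]. In particular, $G_{m,t,k}$ is non-abelian whenever $k\neq1$.

### 3.2. Plane sections

Call a point *inner* if it is a transversal intersection point of $p$ and $q$ at which $abr\ne0$. Such a point is a cusp of $B=\{F=0\}$. All other singular points of $B$ are called *outer*. (This is a more restrictive notion of inner point than that in [6].)

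**Proposition 3.3.** *Let $F$ be irreducible and satisfy (3.1). Assume that there is an inner point and that*
$$3\sum_{P\text{ outer}}(\mu_P+1)<N(n-1).$$
*If $a,b$ are constants and $k\ne1$, the group of $B$ is $G_{m,t,k}$. Otherwise, it is cyclic.*

*Proof.* At an outer point $P$, let $\mathfrak m$ be the maximal ideal and let $J$ be the Jacobian ideal of an affine equation of $B$. Since $J$ is generated by a regular sequence, $\mathfrak mJ^2$ has colength $3\mu_P+3$. Hence there is a nonzero $w\in S_{n-1}$ lying in $\mathfrak mJ^2$ at every outer point. It is coprime to $F$, since $n-1<d$.

Consider the curves $F_L$ with $L$ near $0$. By (3.2), every inner cusp persists. At an outer point, $F_L-F\in\mathfrak mJ^2$, so Nakayama's lemma shows that $F_L$ has the same Jacobian ideal as $F$. Thus every singular point of $B$ persists with the same Milnor number. By semicontinuity there are no other singular points, and the family is equisingular.

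Therefore, $B$ has the same group as a general plane section of $X$. By Zariski's hyperplane section theorem (see [8]), this group is $\pi_1(\mathbb P^3\smallsetminus X)$. The component of $p$ through an inner point is simple and does not divide $a$, so Lemma 3.1 applies. ∎

## 4. Recovering the equation

We show that, if $I_d$ is large, then $Z$ is close to a complete intersection of curves of degrees $\frac12d$ and $\frac23d$. Equation (3.1) is then obtained from Noether's theorem and the following local statement.

**Lemma 4.1.** *Let $P$ be a cusp of $B$. Every $g\in I_P^{es}$ satisfies $(g\cdot B)_P\ge3$. Suppose that $g,g'$ generate $I^{es}_P$, that $(g\cdot B)_P=3$, and that $wF=Ag+fg'$ with $w(P)\ne0$. Then:*

1. *$f,g$ are local coordinates at $P$, and $F\in(f^2,g^2)$ locally;*
2. *any identity $w_1F=A_1f^2+A_2g^2$ implies $A_1(P)=0$.*

*Proof.* In suitable coordinates, $B$ is given by $y^2+x^3=0$ and $I_P^{es}=(y,x^2)$. Hence $(g\cdot B)_P\ge3$, with equality if and only if $g$ is smooth with tangent $y=0$.

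On the smooth curve $g=0$, the functions $F$ and $g'$ have orders $3$ and $2$. Therefore $f$ has order $1$, and $f,g$ are coordinates. In these coordinates, the quadratic part of $F$ is a multiple of $g^2$. The remaining statements follow. ∎

### 4.1. Degrees divisible by six

**Proposition 4.2.** *If $B\in\mathcal N_{6m}$, then $\dim I_{6m}\le N(2m)+N(3m)$. If equality holds and $m\ge3$, then $B$ is of torus type.*

*Proof.* Let $d=6m$ and $h_0(j)=\min\{j+1,3m,7m-1-j\}$. One has
$$H_0:=\sum_{j=0}^dh_0(j)=12m^2-\tfrac12(m-1)(m-2)=N(d)-N(2m)-N(3m),$$
and we need to prove that $H(d)\ge H_0$.

Recall that $\deg Z\ge12m^2$. If $s=0$ or $s<m-2$, the inequality follows from (2.4), and it is strict for $m\ge3$.

Otherwise, (2.6) gives $h(j)\ge\min\{e,h_0(j)\}$ for $j\le d$. This suffices if $e\ge3m$. If $e<3m$, then (2.5) gives
$$H(d)\ge\sum_{j=0}^d\min\{e,h_0(j)\}+4m(3m-e).$$
The right-hand side is concave in $e$. It equals $12m^2$ at $e=0$ and $H_0$ at $e=3m$. Hence $H(d)\ge H_0$, and for $m\ge3$ the inequality is again strict.

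Now let $m\ge3$ and $H(d)=H_0$. Then $e\ge3m$ and $h=h_0$ on $[0,d]$. It follows that $s\le m-2$, so $\deg Z=12m^2$ by (2.4). By (2.3) and Lemma 2.1, the singularities of $B$ are $6m^2$ cusps.

Since $h=h_0$, the ideal $I$ contains a form $g$ of degree $3m$ and a form $g'$ of degree $4m$ not divisible by $g$. Let $j<3m$ be the degree of their greatest common divisor. Lemma 2.2 gives
$$(3m-j)(4m-j)\ge4m(3m-j),$$
so $j=0$. Thus $I=(g,g')$, and $F=Ag+fg'$ with $\deg f=2m$.

By Bézout's theorem, $(g\cdot B)_P=3$ at every cusp, so Lemma 4.1 applies. The forms $f,g$ are coprime because $F$ is irreducible. Hence they meet exactly at the $6m^2$ cusps. By Noether's theorem, $F=A_1f^2+A_2g^2$, where $A_2$ is constant. The form $A_1$ has degree $2m$ and vanishes on $f\cap g$, so it is a multiple of $f$. ∎

### 4.2. Proof of Theorem 1.2

By (2.1), it suffices to consider a sequence of curves $B\in\mathcal N_d$, $d\to\infty$, with
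$$H(d)\le\bigl(\tfrac{23}{72}+o(1)\bigr)d^2,\tag{4.1}$$
and to prove the conclusion, with $t=o(d)$, along a subsequence. We pass to subsequences freely.

*Step 1: the Hilbert function.* Assume that $e/d\to\bar e$ and $s/d\to\bar s$. From (2.4), (4.1), and $\deg Z\ge\frac13d^2$ we get $\bar s\ge\frac16$. Put
$$\varphi(x)=\min\{x,\bar e,\bar s+1-x\},\qquad\varphi_0(x)=\min\{x,\tfrac12,\tfrac76-x\}.$$
By Lemma 2.3,
$$\tfrac{23}{72}\ge\int_0^1\varphi+\max\{0,\tfrac13(1-2\bar e)\}.\tag{4.2}$$

The function
$$y\mapsto\int_0^1\min\{y,\varphi_0\}+\tfrac13(1-2y)$$
is concave on $[0,\frac12]$, with values $\frac13$ and $\frac{23}{72}$ at the endpoints. Hence (4.2) forces $\bar e\ge\frac12$. Then $\varphi\ge\varphi_0$, and (4.2) gives $\varphi=\varphi_0$ on $[0,1]$. In particular, $\bar s=\frac16$, and (2.4) yields
$$\deg Z=\bigl(\tfrac13+o(1)\bigr)d^2.\tag{4.3}$$

Fix $x\in[0,1]$. Subtracting from (4.1) the lower bounds (2.6) for $xd<j\le d$, we get $H(\lfloor xd\rfloor)\le\bigl(\int_0^x\varphi_0+o(1)\bigr)d^2$. With $y_+=\max\{y,0\}$, this reads
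$$\dim I_{\lfloor xd\rfloor}\ge\tfrac12\Bigl((x-\tfrac12)_+^2+(x-\tfrac23)_+^2-o(1)\Bigr)d^2.\tag{4.4}$$

*Step 2: the singularities.* By (2.3) and (4.3), $\sum(3\tau_P-\nu_P)=o(d^2)$. Lemma 2.1 shows that the singular points other than cusps contribute $o(d^2)$ to $\sum\tau_P$. The same then holds for $\sum\nu_P$ and $\sum\mu_P$. Hence $B$ has $(\frac16+o(1))d^2$ cusps.

We say *almost all cusps* for all but $o(d^2)$ of them, and call a nonzero form *small* if its degree is $o(d)$. By Bézout's theorem, a small form is nonzero at almost all cusps. We also use the following observation.

$(*)$ Let $Y'\subset Y$ be zero-dimensional schemes with $\deg Y-\deg Y'=o(d^2)$. If a form $A$ vanishes on $Y'$, then $wA$ vanishes on $Y$ for some small $w$.

Indeed, this imposes only $o(d^2)$ linear conditions on $w$.

*Step 3: an approximate complete intersection.* Let $g_0\in I$ be a nonzero form of least degree. By (4.4), $\deg g_0\le(\frac12+o(1))d$. The opposite inequality follows from Bézout's theorem, as $g_0$ meets $B$ with multiplicity at least three at each cusp.

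Fix $0<\kappa<\frac13$ and let $j=\lfloor(\frac23+\kappa)d\rfloor$. Let $D$ be the greatest common divisor of the forms in $I_j$; it divides $g_0$. Let $\beta$ be any limit point of $\deg D/d$. Since $\dim I_j\le N(j-\deg D)$, inequality (4.4) gives $\beta<\frac12$.

For a general $g_1\in I_j$, the forms $g=g_0/D$ and $g'=g_1/D$ are coprime and vanish on $Z:D$. By Lemma 2.2,
$$(\tfrac12-\beta)(\tfrac23+\kappa-\beta)\ge\tfrac23(\tfrac12-\beta),$$
so $\beta\le\kappa$. Letting $\kappa\to0$ sufficiently slowly, we can assume that $D$ is small. We obtain coprime forms $g,g'$, of degrees $(\frac12+o(1))d$ and $(\frac23+o(1))d$, that lie in $I_P^{es}$ at almost all cusps.

The scheme $g\cap g'$ has degree $(\frac13+o(1))d^2$, and so does its intersection with $Z$. By $(*)$ and Noether's theorem,
$$wF=Ag+fg',$$
where $w$ is small and $\deg f=(\frac13+o(1))d$.

Bézout's theorem, applied to $g\cap g'$ and to $g\cap B$, shows that $(g,g')=I_P^{es}$ and $(g\cdot B)_P=3$ at almost all cusps. Thus Lemma 4.1 applies at almost all cusps.

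Divide $f$ and $g$ by their greatest common divisor, which is a unit at these cusps. The new forms still meet in at least $(\frac16-o(1))d^2$ points. Hence their degrees remain $(\frac13+o(1))d$ and $(\frac12+o(1))d$.

*Step 4: the equation.* The cusps just considered account for all but $o(d^2)$ of the degree of each of the schemes $f\cap g$ and $f^2\cap g^2$. By Lemma 4.1 and $(*)$,
$$w_1F=A_1f^2+A_2g^2$$
with $w_1$ small, and $A_1$ vanishes at almost all cusps.

Applying $(*)$ again, we get $w_2A_1\in(f,g)$ with $w_2$ small. The degree of $w_2A_1$ is less than $\deg g$, so it is a multiple of $f$. Thus,
$$r_0F=a_0f^3+b_0g^2$$
with $r_0,a_0,b_0$ of degree $o(d)$. Neither $a_0$ nor $b_0$ is zero, since $F$ is irreducible of degree $d$.

The greatest common divisor $c$ of the two summands divides $a_0b_0$. Hence it is small and divides $r_0$. Put $r=r_0/c$ and write
$$a_0f^3/c=ap^3,\qquad b_0g^2/c=bq^2,$$
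with $a$ cube-free and $b$ square-free. All prime factors of $ab$ divide $a_0b_0$, so $a$ and $b$ are small. At almost all cusps, $p$ and $q$ differ from $f$ and $g$ by units.

We have obtained an identity (3.1) with $t=o(d)$ and $n=(\frac12+o(1))d$, for which almost all cusps are inner. By Step 2, the outer points have total Milnor number $o(d^2)$, whereas $N(n-1)=(\frac18+o(1))d^2$. Thus Proposition 3.3 applies. Since the group of $B$ is not cyclic, $a$ and $b$ are constants, $k\ne1$, and the group is $G_{m,t,k}$. ∎

## 5. The moduli count

Fix $d$ and $t\equiv-d\bmod6$, put $m=(d+t)/6$, and assume that $t<m$. Let $\mathcal Q_t$ be the constructible set of triples $(p,q,r)$ as in Section 1.1, with $r$ dividing $p^3+q^2$. It maps to $\mathbb P(S_d)$ by $F=(p^3+q^2)/r$.

**Lemma 5.1.** *The nonempty fibers of this map have dimension two, and*
$$\dim\mathcal Q_t\le N(2m)+N(3m-t)+N(t).$$

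*Proof.* The fiber through $(p,q,r)$ contains the triples $(\lambda^2p,\lambda^3q,\lambda'r)$. Take an arc in a fiber and rescale $r$ so that the form $F$ is constant along it. Differentiating, we get
$$p^2(3r\dot p-\dot rp)+q(2r\dot q-\dot rq)=0.$$
The second bracket is divisible by $p^2$ and has degree $3m+t<4m$. Hence both brackets vanish. Since $r$ and $q$ are coprime, $\dot r$ is proportional to $r$. Thus the arc consists of rescalings.

For the second statement, fix $p$ and $r$, and let $q,q'$ be two admissible forms. Then $r$ divides $(q-q')(q+q')$, and no prime factor of $r$ divides both factors. Therefore $q$ lies in finitely many classes modulo $r$. ∎

### 5.1. The principal families

Let $t\in\{0,2,3,4,5,7\}$, let $k$ and $\delta$ be as in Table 1, and put $l=\lceil t/2\rceil$. We define an irreducible subset $\mathcal Q_t^*\subset\mathcal Q_t$. For $t=0$, let $\mathcal Q_0^*=\mathcal Q_0$. For $t>0$, choose $r$ and an auxiliary form $g$ as follows:

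- if $t$ is prime, let $r=\ell^t$ and $g=\ell^l$, where $\ell$ is a linear form;
- if $t=4$, let $r=g^2$, where $g$ is a quadratic form.

In both cases $\deg g=l$ and $r$ divides $g^2$. Let $\mathcal Q_t^*$ consist of the triples with $p,q$ coprime and
$$p=-(u^2+2cg),\qquad q=u^3+3ucg+rz,\tag{5.1}$$
where $u\in S_m$, $c\in S_{2m-l}$, and $z\in S_{3m-t}$. Direct expansion shows that $r$ divides $p^3+q^2$.

**Lemma 5.2.** *One has $\dim\mathcal Q_t^*=N(2m)+N(3m-t)-lm+\delta+2$. A general point of $\mathcal Q_t^*$ defines a reduced irreducible curve with group $G_{m,t,k}$.*

*Proof.* The dimension is clear for $t=0$. Let $t>0$ and fix $r$ and $g$. The pair $(p,q)$ determines $u\equiv-q/p$ modulo $g$. A change of $u$ by a multiple of $g$ can be absorbed into $c$ and $z$. Once $u$ is chosen, $c$ and $z$ are determined. Hence the pairs depend on
$$N(m)-N(m-l)+N(2m-l)+N(3m-t)=N(2m)+N(3m-t)-lm$$
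parameters. The form $r$ adds $\delta+2$ more.

At a general point, $p$ is reduced by Bertini's theorem. Choose $w$ coprime to $F$. By Lemma 3.1 and Zariski's hyperplane section theorem, replacing $q$ with $q+rwL$ for a general $L\in S_1$ gives a curve with group $G_{m,t,k}$. The abelianization of this group is $\mathbb Z_d$, so the curve is reduced and irreducible. The points so obtained are dense in $\mathcal Q_t^*$, and the group is constant on a dense open subset. ∎

### 5.2. The other quasi-torus structures

**Lemma 5.3.** *For $t=0,2,4$ one has $\mathcal Q_t=\mathcal Q_t^*$. For $t=3,5,7$ one has $\dim\mathcal Q_t=\dim\mathcal Q_t^*$.*

*Proof.* Let $t>0$. Modulo $r$, the fraction $U=-q/p$ satisfies $U^2=-p$ and $U^3=q$.

First, let $r=g^2$ with $g$ a reduced conic. Then $U$ is regular on each component of $g$, because $U^2$ is. If there are two components, the two values at their common point agree, since both their squares and their cubes do. Hence $U\equiv u\bmod g$ for a form $u$. Squaring and cubing modulo $g^2$ gives (5.1).

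In all other cases $r=\ell^t$. Take $\ell$ for one of the coordinates and expand in powers of $\ell$, with binary forms as coefficients:
$$-p=u^2+p_1\ell+p_2\ell^2+\cdots,\qquad u\ne0,\quad\deg u=m.$$
The first $t$ coefficients of the series $(-p)^{3/2}=u^3+\cdots$ must be polynomials, and they determine $q$ modulo $\ell^t$. For $t=2$, this is exactly (5.1). For $t=3$, it means that $u$ divides $p_1^2$.

Let $t\ge4$ and put $y=p_1/u$. The coefficient of $\ell^3$ is
$$\tfrac32up_3+\tfrac34p_2y-\tfrac1{16}y^3.$$
Hence $y$ is integral over the polynomial ring, and so it is a polynomial. We can therefore write $-p=\tilde u^2+2c\ell^2$, where $\tilde u=u+u_1\ell$ and $c=c_0+c_1\ell+\cdots$. Then
$$(-p)^{3/2}=\tilde u^3+3\tilde uc\,\ell^2+\frac{3c^2}{2\tilde u}\,\ell^4-\frac{c^3}{2\tilde u^3}\,\ell^6+\cdots.\tag{5.2}$$
For $t=4$, this gives (5.1) with $g=\ell^2$.

So far, $p$ depends on $N(2m)-m$ parameters for $t=3$, and on $N(2m)-2m$ parameters for $t=5,7$. We need $m$ further conditions for $t=3,5$, and $2m$ further conditions for $t=7$.

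Stratify by the multiplicities of the zeros of $u$. A zero of multiplicity $i$ costs $i-1$ conditions on $u$. For $t=3$, the form $p_1$ must vanish at this zero; for $t=5$, so must $c_0$. This makes $i$ conditions, and $m$ in total.

For $t=7$, let $j$ be the order of $c_0$ at the zero in question.

- Suppose that $j<i$. The coefficient of $\ell^5$ in (5.2) shows that $2c_1u-c_0u_1$ has order at least $2i-j$. Hence $u_1$ has order at least $i-j$, and the first $i-j$ Taylor coefficients of $c_1$ are determined. Together with the $j$ conditions on $c_0$, this gives $2i-j\ge i+1$ conditions.
- Suppose that $j\ge i$. This is $i$ conditions on $c_0$. The coefficient of $\ell^6$ differs from $\frac32(c_1-u_1c_0/u)^2/u$ by a function regular at the zero. This prescribes the value of $c_1$, giving $i+1$ conditions.

With the conditions on $u$, each zero contributes at least $2i$, and the total is at least $2m$.

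In all cases the conditions are independent. They are imposed first on $u$, and then either on $p_1$ or successively on $c_0$, $u_1$, $c_1$. At each of these later stages, they are at most $m$ Hermite interpolation conditions on a binary form of degree at least $m-1$. ∎

### 5.3. Proof of Theorems 1.1 and 1.3

Let $d=6m$. By Lemmas 5.1 and 5.2, the image of $\mathcal Q_0$ is irreducible of dimension $N(2m)+N(3m)-1$, and its general member lies in $\mathcal N_d$. Theorem 1.3 now follows from (2.1) and Proposition 4.2.

For Theorem 1.1, let $t_0$ be the value in Table 1. It is the least non-negative integer other than $1$ that is congruent to $-d$ modulo $6$. Put
$$\Psi(t)=N\Bigl(\frac{d+t}3\Bigr)+N\Bigl(\frac{d-t}2\Bigr)=\frac{13}{72}d^2+\frac54d-\frac5{36}td+O(t^2+1).$$
By Lemmas 5.1 and 5.2, $\dim\mathcal N_d$ is at least the number stated in the theorem. Since $\lceil t_0/2\rceil\le4$, this gives
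$$\dim\mathcal N_d\ge\Psi(t_0)-\tfrac23d-O(1).\tag{5.3}$$

Fix a small $\eta>0$. For $d$ large, Theorem 1.2 applies to a general curve in any component of maximal dimension. Hence this component lies in the closure of the image of some $\mathcal Q_t$ with $t\le\eta d$, and the group of its general curve is $G_{m,t,k}$. A linear form is not a proper power, so either $t=t_0$ or $t\ge t_0+6$.

If $\eta$ is small enough and $d$ is large, $\Psi(t)+N(t)$ decreases on $[0,\eta d]$. Thus, for $t\ge t_0+6$, Lemma 5.1 bounds the dimension of the component by
$$\Psi(t_0)-\tfrac56d+O(1),$$
contradicting (5.3). Therefore $t=t_0$, and the dimension is given by Lemmas 5.1–5.3.

If $d$ is odd, then $t_0$ is prime and necessarily $k=t_0$. If $d$ is even, then $\mathcal Q_{t_0}=\mathcal Q^*_{t_0}$ is irreducible. In this case the component is unique, and Lemma 5.2 gives its group. ∎

### 5.4. Concluding remarks

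The proof of Theorem 1.2 does not provide explicit values of $\epsilon$ and $d_0$. Accordingly, for $d\not\equiv0\bmod6$, we have no explicit degree from which Theorem 1.1 holds. The method also gives no information on rigid curves, such as the maximizing sextics whose groups are left open in [1].

By Lemma 2.2, a stratum in $\mathcal N_d$ that has the expected dimension $N(d)-1-\deg Z$ has dimension at most $\frac16d^2+\frac32d$. It would be interesting to know whether every stratum in $\mathcal N_d$ of larger dimension consists of curves with quasi-torus structures.

## References

1. A. Akyol, A. Degtyarev, *Geography of irreducible plane sextics*, Proc. Lond. Math. Soc. (3) **111** (2015), 1307–1337.
2. J. I. Cogolludo-Agustín, E. Elduque, *The fundamental group of the complement of a generic fiber-type curve*, arXiv:2507.15814.
3. J. I. Cogolludo-Agustín, A. Libgober, *Mordell–Weil groups of elliptic threefolds and the Alexander module of plane curves*, J. Reine Angew. Math. **697** (2014), 15–55.
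4. E. D. Davis, *0-dimensional subschemes of $\mathbb P^2$: new application of Castelnuovo's function*, Ann. Univ. Ferrara **32** (1986), 93–107.
5. A. Degtyarev, *Oka's conjecture on irreducible plane sextics*, J. Lond. Math. Soc. (2) **78** (2008), 329–351.
6. A. Degtyarev, *Fundamental groups of symmetric sextics. II*, arXiv:0805.2277.
7. P. Deligne, *Le groupe fondamental du complément d'une courbe plane n'ayant que des points doubles ordinaires est abélien*, Séminaire Bourbaki, exp. 543 (1979/80).
8. A. Dimca, *Singularities and topology of hypersurfaces*, Springer, 1992.
9. W. Fulton, *On the fundamental group of the complement of a node curve*, Ann. of Math. **111** (1980), 407–409.
10. M. Green, *Components of maximal dimension in the Noether–Lefschetz locus*, J. Differential Geom. **29** (1989), 295–302.
11. G.-M. Greuel, C. Lossen, E. Shustin, *Castelnuovo function, zero-dimensional schemes and singular plane curves*, J. Algebraic Geom. **9** (2000), 663–710.
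12. G.-M. Greuel, C. Lossen, E. Shustin, *Introduction to singularities and deformations*, Springer, 2007.
13. S. Kleiman, R. Piene, *Enumerating singular curves on surfaces*, Contemp. Math. **241** (1999), 209–238.
14. C. T. C. Wall, *Singular points of plane curves*, Cambridge Univ. Press, 2004.
15. J. Milnor, *On the 3-dimensional Brieskorn manifolds $M(p,q,r)$*, Ann. of Math. Studies **84** (1975), 175–225.
16. A. Némethi, *On the fundamental group of the complement of certain singular plane curves*, Math. Proc. Cambridge Philos. Soc. **102** (1987), 453–457.
17. M. V. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. (4) **16** (1983), 305–344.
18. M. Oka, *Some plane curves whose complements have non-abelian fundamental groups*, Math. Ann. **218** (1975), 55–65.
19. I. Shimada, *A weighted version of Zariski's hyperplane section theorem and fundamental groups of complements of plane curves*, arXiv:alg-geom/9505004.
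20. I. Shimada, *On projective plane curves whose complements have finite non-abelian fundamental groups*, arXiv:alg-geom/9505017.
21. C. Voisin, *Une précision concernant le théorème de Noether*, Math. Ann. **280** (1988), 605–611.
22. O. Zariski, *On the problem of existence of algebraic functions of two variables possessing a given branch curve*, Amer. J. Math. **51** (1929), 305–328.
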